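# Orthogonal nets and the Riemann mapping theorem

Claude

*Autonomous unpublished manuscript*

**Summary.** A Riemann mapping theorem for orthogonal systems is proved in arbitrary dimension: every bounded domain in $\mathbb R^n$ that is diffeomorphic to a ball is the diffeomorphic image of an open cube under a real analytic orthogonal net. In fact, these nets are dense, in the fine $C^0$ topology, among all diffeomorphisms of the cube onto the domain. As a consequence, the Dirichlet problem for orthogonal systems is solvable for the boundary values of any smooth embedding of the closed cube. The nets are obtained as limits of iterated Ribaucour transforms of Cartesian coordinates.

## 1. Introduction

In the plane, the Riemann mapping theorem provides every simply connected domain with an orthogonal net. For $n\ge3$, Liouville's theorem leaves only the Möbius transformations as conformal maps. Dropping the condition on lengths and keeping the right angles, one arrives at the orthogonal systems of Lamé and Darboux [6], a much larger Möbius invariant class.

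Their local theory is well developed. The equations were integrated by Zakharov [14] and Krichever [12], and local existence in Riemannian 3-manifolds is due to DeTurck and Yang [7]. Bobenko and Hertrich-Jeromin [3] treated Ribaucour pairs of smooth and discrete orthogonal nets in Möbius geometry, with global questions in higher dimensions in mind. The Goursat problem and the convergence of discrete nets were studied in [4].

Globally, orthogonal systems appear to be rigid. By Dupin's theorem, the faces of a regularly parametrized closed cube must meet along curvature lines. Moreover, for $n\ge4$ the $n(n-1)/2$ orthogonality conditions outnumber the unknowns, and the solutions depend on functions of only two variables. The purpose of this paper is to show that on the *open* cube this rigidity restricts neither the shape of the image nor the approximate position of the coordinate lines: *every diffeomorphism of the open cube onto a bounded domain can be approximated, with an error decaying as fast as one likes at the boundary, by a real analytic orthogonal net onto the same domain.*

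First, we recall the vectorial Ribaucour transformation and its permutability theorem, due to Liu and Mañas [13] (cf. [5]). Then, we prove two facts on plane nets. One is a density lemma, whose closest predecessor is Ganzha's local completeness theorem for Ribaucour transformations [9]. The other shows that thin layers with a rotated frame can imitate a shear. The layers are reminiscent of convex integration [10], but they solve the equations exactly.

By permutability, these layers can be inserted into an $n$-dimensional system without disturbing it on a given cube. Generating diffeomorphisms by shears, an idea borrowed from Andersén and Lempert [2] (cf. [1]), we obtain a relative approximation result. In the last part, an exhaustion yields the mapping theorem.

## 2. Ribaucour transforms of orthogonal systems

Throughout, $n\ge2$, vectors are columns, and
$$B_r=[-r,r]^n,\qquad \Delta_r=\{x\in\mathbb C^n:\ |x_i|\le r\}.$$

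**Definition.** *An orthogonal net is a smooth map from a domain of $\mathbb R^n$ to $\mathbb R^n$ whose partial derivatives are nonzero and pairwise orthogonal. A frame is a smooth map $E=(e_1,\dots,e_n):B_b\to O(n)$. A smooth map $W:B_b\to\mathbb R^n$ is a Combescure map of $E$ if $\partial_iW=l_i(W)\,e_i$ with functions $l_i(W)$.*

Thus, a Combescure map is an orthogonal net wherever its Lamé functions $l_i(W)$ do not vanish. For two Combescure maps $V,W$ of the same frame, the form $V^TdW$ is closed, since $\partial_iV\perp\partial_jW$ for $i\ne j$.

**Definition (Ribaucour data).** *Data for $E$ consist of an $m\times n$ matrix $\Gamma$ whose rows are Combescure maps, a Combescure map $W$, and potentials $\Omega,U$ with*
$$d\Omega=\Gamma\,d\Gamma^T,\qquad \Omega+\Omega^T=\Gamma\Gamma^T,\qquad dU=\Gamma\,dW. \tag{1}$$
*Where $\det\Omega\neq0$ we put*
$$Z=\Omega^{-1}U,\qquad f=W-\Gamma^TZ,\qquad R=1-\Gamma^T\Omega^{-1}\Gamma,$$
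*and call $f$ the transform.*

We allow $m=0$, and we omit $W,U$ when only $R$ matters. The second condition in (1) need only be checked at $0$, as both sides have the same differential. It implies
$$R^TR=1,\qquad \Gamma R=-\Omega^T\Omega^{-1}\Gamma,\qquad \Gamma R^T=-\Omega\,\Omega^{-T}\Gamma. \tag{2}$$
From $dZ=\Omega^{-1}\Gamma(dW-d\Gamma^TZ)$ we get $df=R\,(dW-d\Gamma^TZ)$. Hence $f$ is a Combescure map of the frame $RE$, and
$$l_i(f)(x)=l_i(W-\Gamma^Tz)(x)\quad\text{for the constant vector } z=Z(x). \tag{3}$$

We will need the following known fact with its integration constants.

**Theorem (permutability, cf. [13], [5]).** *Let $(\Gamma_0,\Omega_0)$ be data for $E$, with $\Omega_0$ invertible everywhere, and let $(\tilde\Gamma,\tilde\Omega,\tilde W,\tilde U)$ be data for $R_0E$. Then there are data for $E$ that have the same transform, with the same frame $\tilde RR_0E$, wherever $\tilde\Omega$ is invertible.*

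To see this, note that the columns of $\Gamma_0^T\Omega_0^{-1}$ are transforms of $W=0$, hence Combescure maps of $R_0E$. For any Combescure map $\tilde V$ of $R_0E$ we can therefore define
$$Y=-\int_0^x\Omega_0^{-T}\Gamma_0\,d\tilde V,\qquad V=\tilde V+\Gamma_0^TY,\qquad P_V=\Omega_0Y. \tag{4}$$
Then $dV=R_0^Td\tilde V+d\Gamma_0^TY$, and $dP_V=\Gamma_0dV$ by (2). So $V$ is a Combescure map of $E$ with transform $\tilde V$.

Applying (4) to $\tilde W$ gives $(W,p)$. Applying it to the columns of $\tilde\Gamma^T$ gives $(\Gamma_1^T,P)$. With $C=\Gamma_1\Gamma_0^T-P^T$, put
$$\Gamma=\begin{pmatrix}\Gamma_0\\ \Gamma_1\end{pmatrix},\qquad
\Omega=\begin{pmatrix}\Omega_0&P\\ C&\tilde\Omega+C\Omega_0^{-1}P\end{pmatrix},\qquad
U=\begin{pmatrix}p\\ \tilde U+C\Omega_0^{-1}p\end{pmatrix}.$$
We have $dC=\Gamma_1d\Gamma_0^T$, and (2) gives $\tilde\Gamma R_0=\Gamma_1-C\Omega_0^{-1}\Gamma_0$. Consequently,
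$$\Gamma_1dW-d(C\Omega_0^{-1}p)=(\Gamma_1-C\Omega_0^{-1}\Gamma_0)(dW-d\Gamma_0^T\,\Omega_0^{-1}p)=\tilde\Gamma\,d\tilde W,$$
and likewise for $(\Gamma_1^T,P)$. This proves the differential conditions in (1). The algebraic one holds at $0$, where $P=0$ and $\Gamma_1=\tilde\Gamma$. Finally, $\tilde\Omega$ is the Schur complement of $\Omega_0$ in $\Omega$, so block elimination yields
$$f=\tilde W-\tilde\Gamma^T\tilde\Omega^{-1}\tilde U,\qquad R=\tilde RR_0 .$$

Next, we single out transformations that have no effect on a half space. For a fixed $c>0$, we call $\{x_2\le c\}$ the *lower part*.

**Definition.** *Data $(\Gamma,\Omega)$ are idle if $\Omega$ is invertible everywhere and the rows of $\Gamma$ fall into two blocks $A,A'$ of equal size such that, on the lower part,*
$$A'=0,\qquad \Omega=\begin{pmatrix}*&1\\-1&0\end{pmatrix}.$$

If $(\Gamma_0,\Omega_0)$ is idle, then (4) gives $V=\tilde V$ and $P_V=(\int_0^x A\,d\tilde V,\ 0)$ on the lower part. There, $R_0=1$ and the composed data take the form
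$$\Gamma=\begin{pmatrix}A\\0\\ \tilde\Gamma\end{pmatrix},\qquad
\Omega=\begin{pmatrix}*&1&*\\-1&0&0\\ *&0&\tilde\Omega\end{pmatrix},\qquad
W=\tilde W,\qquad U=\begin{pmatrix}*\\0\\ \tilde U\end{pmatrix}. \tag{5}$$
The off-diagonal stars that belong to a row of $\tilde\Gamma$ vanish if this row vanishes on the lower part. Thus,

**Corollary.** *The composition of idle data is idle. Data of the form (5) have $\det\Omega=\det\tilde\Omega$ and transform $\tilde W-\tilde\Gamma^T\tilde\Omega^{-1}\tilde U$, whatever $A$ and the starred entries are.*

Data for the frame $E\equiv1$ will be called *Cartesian*. This just means that the $i$-th column of $\Gamma$ and the $i$-th entry of $W$ depend only on $x_i$. Polynomial Cartesian data are defined on all of $\mathbb C^n$. Together with their transform, they will be called a *rational system*.

**Lemma (polynomial data).** *Suppose Cartesian data on $B_b$, $b>r$, agree near $B_r$ with polynomial data. Then there are polynomial Cartesian data converging to the former in $C^1(B_b)$ and to the latter uniformly on $\Delta_r$.*

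Indeed, the differences of the entries of $\Gamma$ and $W$ are functions of one variable that vanish near $[-r,r]$. Extend their derivatives by zero to the compact set $\{|z|\le r\}\cup[-b,b]\subset\mathbb C$, whose complement is connected. By Mergelyan's theorem these derivatives are uniform limits of polynomials, which we may take real. Now integrate from $0$, and define $\Omega,U$ by (1) with unchanged values at $0$.

## 3. Orthogonal nets in the plane

In this section $n=2$, and we work on a square $B_b$ with $b>c$. An angle $\Theta$ determines the frame
$$e_1=(\cos\Theta,-\sin\Theta),\qquad e_2=(\sin\Theta,\cos\Theta).$$
The map $W=p_1e_1+p_2e_2$ is a Combescure map if and only if
$$\partial_1p_2=(\partial_1\Theta)\,p_1,\qquad \partial_2p_1=-(\partial_2\Theta)\,p_2. \tag{6}$$

By Picard iteration, (6) has a unique solution for given Goursat data: $p_1=\psi(x_1)$ on the bottom edge and $p_2=\chi(x_2)$ on the left edge. The solution is smooth if $\Theta,\psi,\chi$ are.

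Let $X$ be the Banach algebra of functions with continuous derivatives $\partial_1,\partial_2,\partial_1\partial_2$, and let $X_0$ be the subspace of those vanishing on the lower part. Differentiating (6) expresses $\partial_1\partial_2p_i$ through $p_1,p_2$, and one integration then gives $\partial_1p_1$ and $\partial_2p_2$. So the $p_i\in X$ depend continuously on $\Theta\in X$ and $\psi,\chi\in C^1$.

**Lemma (density).** *The angles of the frames $R$ of idle Cartesian data are dense in $X_0$.*

Let $\mathcal C\ni0$ be their closure, and fix $\Theta\in\mathcal C$. Denote by $W_\psi$ and $V_\chi$ the solutions of (6) with Goursat data $(\psi,0)$ and $(0,\chi)$. Here $\psi,\chi$ are smooth and $\chi=0$ on $[-b,c]$, so that $V_\chi=0$ on the lower part.

Given finitely many pairs $(\psi_j,\chi_j)$, take the $\sqrt s\,W_{\psi_j}$ as the rows of $A$ and the $\sqrt s\,V_{\chi_j}$ as the rows of $A'$, and put
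$$\Omega(0)=\begin{pmatrix}\frac12AA^T(0)&1\\-1&0\end{pmatrix}.$$
For small $s>0$ this gives
$$R=1+s\sum_j\big(W_{\psi_j}V_{\chi_j}^T-V_{\chi_j}W_{\psi_j}^T\big)+O(s^2).$$
The construction is continuous in $\Theta$, and for smooth $\Theta$ it produces idle data. By the corollary, the new angle therefore lies in $\mathcal C$:
$$\Theta+s\xi+O(s^2)\in\mathcal C,\qquad \xi=\sum_j\det(W_{\psi_j},V_{\chi_j}). \tag{7}$$

These $\xi$ are dense in $X_0$. On the left edge, $\det(W_\psi,V_\chi)=\psi(-b)\chi$. Hence it suffices to approximate functions that vanish on this edge, using $\psi(-b)=0$. For such functions, the norm of $X$ is equivalent to the maximum norm of the mixed derivative.

By the Picard series, the components $p_i$ of $W_\psi$ and their derivatives $\partial_1,\partial_2,\partial_1\partial_2$ are integrals $\int_{-b}^{x_1}k(x,t)\psi'(t)\,dt$ with continuous kernels. The only exception is $\partial_1p_1$, which has the additional term $\psi'(x_1)$. The symmetric statement holds for $V_\chi$. Consequently,
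$$\partial_1\partial_2\det(W_\psi,V_\chi)=(1+\mathcal K)(\psi'\otimes\chi'),$$
where $\mathcal K$ is a sum of Volterra integrals in $x_1$, in $x_2$, and in both variables. For large $\lambda$, $\mathcal K$ is a contraction in the maximum norm weighted by $e^{-\lambda(x_1+x_2)}$. So $1+\mathcal K$ is invertible on the continuous functions that vanish on the lower part. The products $\psi'\otimes\chi'$ span a dense subspace of these, which proves the density of the $\xi$.

Now suppose $\Theta^*\in X_0\setminus\mathcal C$. Ekeland's principle [8] provides $\Theta\in\mathcal C$ such that
$$\|\Theta'-\Theta^*\|+\tfrac12\|\Theta'-\Theta\|\ \ge\ \|\Theta-\Theta^*\|=:d>0\qquad\text{for all }\Theta'\in\mathcal C.$$
Choose $\xi$ within $d/4$ of $\Theta^*-\Theta$, and take $\Theta'$ from (7). The left side is then at most $d-sd/8+O(s^2)$. This contradiction proves the lemma.

Our second tool concerns a *shear*
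$$\Psi(x)=(x_1+a(x_2),\,x_2), \tag{8}$$
where $a$ is smooth, nondecreasing, zero on $(-\infty,c]$ and eventually constant. Let $\mathcal W$ be a finite dimensional space of maps $W=(F(x_1),G(x_2))$ with $F,G\in C_c^\infty(\mathbb R)$.

**Lemma (lamination).** *There are smooth angles $\Theta_N:B_b\to[0,\pi/2)$ and linear maps $S_N$ from $\mathcal W$ to the Combescure maps of $\Theta_N$, with $\Theta_N=0$ and $S_NW=W$ on the lower part. Uniformly for $W$ in bounded subsets of $\mathcal W$, they satisfy:*

(i) *$S_NW\to W\circ\Psi$ uniformly, and the lengths of the $x_2$-lines of $S_NW$ stay bounded;*

(ii) *for each $\mu>0$ and all large $N$, both Lamé functions of $S_NW$ are positive at $x$ whenever both Lamé functions of $W$ are at least $\mu$ at $\Psi(x)$.*

For the construction, divide a fixed interval containing the support of $a'$ by equally spaced points $c=c_0<\dots<c_N$. Put
$$h=1/N,\qquad h_k=a(c_k)-a(c_{k-1})=O(h),\qquad \sigma=\delta\sqrt h,$$
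where $\delta\in(0,h]$ will be chosen small depending on $N$. For $1\le k\le N$, the *$k$-th layer* is
$$x_1=\tau,\qquad x_2=c_k+\sigma(\tau+u),\qquad 0\le u\le\ell:=h_k+2\delta^2.$$
For small $\delta$, the layers are disjoint within $|x_1|\le b$ and miss the lower part.

Outside the layers, let $\Theta_N=0$. Inside a layer, let $\Theta_N$ be a smooth function of $u$ with values in $[0,\frac\pi2-\delta]$ that vanishes near $u=0$ and $u=\ell$ and equals $\frac\pi2-\delta$ on $[\delta^2,\delta^2+h_k]$.

Since $\partial_1=\partial_\tau-\partial_u$ and $\sigma\partial_2=\partial_u$, a map $w(u,\tau)$ is a Combescure map in the layer if
$$\partial_uw=e_2e_2^T\,\partial_\tau w. \tag{9}$$
In that case
$$l_1=\langle e_1,\partial_\tau w\rangle,\qquad \sigma l_2=\langle e_2,\partial_\tau w\rangle.$$
The coefficient in (9) is symmetric and independent of $\tau$. By Fourier transformation, its Cauchy problem is solvable for $\tau\in\mathbb R$, and the evolution preserves all Sobolev norms.

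Fix $\zeta\in C^\infty_c(\mathbb R)$ equal to $1$ on $[-b-1,b+1]$. Start with $(F_0,G_0)=(F,G)$. In the $k$-th layer, solve (9) with initial value
$$w(0,\tau)=\Big(F_{k-1}(\tau),\ G_{k-1}(c_k)+\zeta(\tau)\big[G_{k-1}(c_k+\sigma\tau)-G_{k-1}(c_k)\big]\Big),$$
and define
$$F_k(\tau)=w^1(\ell,\tau),\qquad G_k\big(c_k+\sigma(\tau+\ell)\big)=G_{k-1}(c_k+\sigma\tau)+\zeta(\tau)\big[w^2(\ell,\tau)-w^2(0,\tau)\big].$$
Let $S_NW$ be $W$ below the first layer, $w$ in each layer, and $(F_k(x_1),G_k(x_2))$ from the $k$-th layer up to the next. Because $\Theta_N$ vanishes near the edges of the layers, the pieces fit smoothly. Clearly $S_N$ is linear.

To estimate, put $e=(\cos\delta,\sin\delta)$. On the middle part of a layer, $e_2=e$ and (9) merely translates the $e$-component of $w$. The two other parts have width $\delta^2$. Hence, in each Sobolev norm,
$$w(u,\cdot)=w(0,\cdot)+\big\langle e,\ w(0,\cdot+u')-w(0,\cdot)\big\rangle\,e+O(\delta^2), \tag{10}$$
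where $0\le u'\le h_k$, and $u'=h_k$ for $u=\ell$.

Outside an $O(\sigma)$-neighbourhood of $c_k$, the function $G_k$ is the translate of $G_{k-1}$ by $\sigma\ell$. So, near $c_k$ and to its right, $G_{k-1}$ is a translate of $G$ by $O(\sigma)$. Induction on $k$ in (10) now shows that, for fixed $N$ and $\delta\to0$,
$$F_k\to F(\cdot+a(c_k))\quad\text{in every Sobolev norm.}$$
Fix $\delta$ so small that these differences are $O(h)$ in $H^3$. Then (10) gives, in $C^1$ and with constants independent of $N$ and $k$,
$$w^1(u,\cdot)-w^1(0,\cdot)=O(h),\qquad w^2(u,\cdot)-w^2(0,\cdot)=O(\delta h)=\sigma\,O(\sqrt h).$$

It follows that $S_NW=W\circ\Psi+O(h)$. Let $\alpha,\beta$ denote the Lamé functions of $W$ at $\Psi(x)$. Outside the layers we obtain
$$l_1=\alpha+O(h),\qquad l_2=\beta+O(\sqrt h),$$
and inside
$$\partial_\tau w=\big(\alpha+O(h),\ \sigma(\beta+O(\sqrt h))\big).$$
Thus an $x_2$-line has length $O(h_k+2\delta^2)$ in the $k$-th layer and bounded speed elsewhere. This proves (i).

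If $\alpha,\beta\ge\mu$ and $N$ is large, then $\partial_\tau w$ has positive components and slope $O(\delta\sqrt h)<\tan\delta$. Such a vector has positive scalar products with $e_1$ and $e_2$ for every angle in $[0,\frac\pi2-\delta]$. This proves (ii).

## 4. Shearing orthogonal systems

We return to arbitrary $n$. The errors of the lamination are small only in $C^0$. To absorb them into diffeomorphisms, we use the following

**Lemma (cut-off).** *Let $K\subset O\subset\mathbb R^n$, with $K$ compact and $O$ open, and let $\eta>0$. There is $\eta'>0$ with the following property. If $M:O\to\mathbb R^n$ is smooth, $|M-\mathrm{id}|<\eta'$, and all leading principal minors of $dM$ are positive, then $M$ agrees on $K$ with a diffeomorphism $H$ of $\mathbb R^n$ that is compactly supported in $O$ and satisfies $|H-\mathrm{id}|<\eta$.*

We prove this for $M_j=(M^1,\dots,M^j,y_{j+1},\dots,y_n)$ by induction on $j$. The case $j=0$ is trivial.

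Choose compact sets $K\subset K_1\subset K_2\subset K_3\subset O$, each in the interior of the next. Choose a smooth function $0\le\beta<\eta/3$ that is supported in the interior of $K_2$, is positive on $K_1$, and satisfies $|\partial_j\beta|\le\frac12$. For small $\eta'<\min_{K_1}\beta$, the map $M_{j-1}$ agrees on $K_3$ with a diffeomorphism $H'$ compactly supported in $O$ such that
$$|H'-\mathrm{id}|<\eta/3,\qquad H'(K)\subset K_1,\qquad H'(K_3)\supset K_2.$$

On $K_2$, the map $M_j\circ H'^{-1}$ changes only the $j$-th coordinate. It replaces it by a function $q$ with $|q-y_j|<\eta'$. Moreover $\partial_jq>0$, since this derivative is the quotient of two consecutive minors. Put
$$\tilde q=\max\{y_j-\beta,\ \min\{q,\ y_j+\beta\}\}\ \text{ on }K_2,\qquad \tilde q=y_j\ \text{ elsewhere}.$$
This Lipschitz function equals $q$ near $K_1$, and $\partial_j\tilde q$ has a positive lower bound almost everywhere.

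Let $\chi$ be a cut-off function, supported in $\operatorname{int}K_2\setminus K_1$, that equals $1$ near the points where $\tilde q$ is not smooth. For a sufficiently fine mollifier $\rho$, the function $\tilde q+\chi\,(\rho*\tilde q-\tilde q)$ is smooth and still has positive $\partial_j$-derivative. Using it as the $j$-th coordinate defines a diffeomorphism $H''$, and $H=H''\circ H'$ completes the induction.

We call a rational system $f$ *regular* on a compact set $K\subset\mathbb R^n$ if, on $K$, we have $\det\Omega\ne0$, all $l_i(f)>0$, and $f$ is injective. It is then regular on a compact neighbourhood of $K$ as well. Fix $r>0$.

**Definition.** *A diffeomorphism $\Psi$ of $\mathbb R^n$ is admissible if the following holds. Suppose we are given*

- *a rational system $f$, regular on $K$;*
- *a compact set $L\subset\Delta_r$ on which $\det\Omega\ne0$;*
- *finitely many compact sets $K_\alpha\subset K$, open sets $O_\alpha\supset f(K_\alpha)$, and $\eta>0$.*

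*Then there is a rational system $\tilde f$, regular on $\Psi^{-1}(K)$, such that*
$$\det\tilde\Omega\neq0\ \text{ and }\ |\tilde f-f|<\eta\quad\text{on }L, \tag{11}$$
$$\tilde f=H_\alpha\circ f\circ\Psi\quad\text{on }\Psi^{-1}(K_\alpha), \tag{12}$$
*where each $H_\alpha$ is a diffeomorphism compactly supported in $O_\alpha$ with $|H_\alpha-\mathrm{id}|<\eta$.*

Applying the definition twice shows that compositions of admissible maps are admissible.

A diffeomorphism $\Psi$ that is a $C^1_{\rm loc}$-limit of admissible maps $\Psi_\nu$ is admissible, too. To see this, apply the definition to $\Psi_\nu$, with $K$ and the $K_\alpha$ slightly enlarged. The remaining error $f\Psi_\nu\Psi^{-1}f^{-1}$ is $C^1$-close to the identity and can be cut off in $O_\alpha$ by a bump function.

Admissibility is also preserved under conjugation by signed permutation matrices $\Pi$. Indeed, the data $\Gamma(\Pi x)\Pi$, $\Omega(\Pi x)$, $\Pi^TW(\Pi x)$, $U(\Pi x)$ have transform $\Pi^Tf(\Pi x)$, with the Lamé functions permuted.

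Finally, an increasing reparametrization of one coordinate that is the identity near $[-r,r]$ is admissible. Composing with it keeps data Cartesian, so the lemma on polynomial data applies, and the error is $C^1$-small.

The essential case is

**Lemma (shear).** *The shear (8), with $c>r$ and acting trivially on $x_3,\dots,x_n$, is admissible.*

Let $f$ have data $(\Gamma,\Omega,W,U)$ and be regular on a compact neighbourhood $K'$ of $K$. Choose $b>c$ with $\Psi^{-1}(K')\subset B_b$. Let $\mathcal W$ be spanned by the plane maps formed by the first two components of $W$ and of each row of $\Gamma$, cut off outside a cube containing $B_b\cup\Psi(B_b)$.

Apply $S_N$ to these two components and leave the others unchanged. This gives Combescure maps $W_N,\Gamma_N$ of the frame $E_N$ that has angle $\Theta_N$ in the first two coordinates and is constant in the others. Define $\Omega_N,U_N$ by (1), with the old values at $0$. On the lower part, all data are unchanged.

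By (i), $\Gamma_N\to\Gamma\circ\Psi$ and $W_N\to W\circ\Psi$ uniformly. Moreover,
$$U_N(x)=U(x_1,c,x_3,\dots,x_n)+\int_c^{x_2}\Gamma_N\,\partial_2W_N\,dx_2.$$
The bound on lengths allows us to replace $\Gamma_N$ by $\Gamma\circ\Psi$ in this integral, with error $o(1)$. An integration by parts then shows that $U_N\to U\circ\Psi$ uniformly. In the same way, $\Omega_N\to\Omega\circ\Psi$. Thus, uniformly on $\Psi^{-1}(K')$,
$$Z_N\to Z\circ\Psi,\qquad R_N\to R\circ\Psi,\qquad f_N\to f\circ\Psi .$$

By (3) and the linearity of $S_N$, the Lamé functions of $f_N$ at $x$ are those of $S_N(W-\Gamma^Tz)$ with $z=Z_N(x)$. The Lamé functions of $W-\Gamma^Tz$ at $\Psi(x)$ converge uniformly to those of $f$, which have a positive lower bound on $K'$. By (ii), all $l_i(f_N)$ are therefore positive on $\Psi^{-1}(K')$ for large $N$.

Now consider $M=f^{-1}\circ f_N\circ\Psi^{-1}$, which converges uniformly to the identity on a fixed compact neighbourhood of $K$. At $y=\Psi(x)$,
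$$dM=\operatorname{diag}\big(l_i(f)(y)\big)^{-1}\,(1+o(1))\,E_N\,\operatorname{diag}\big(l_i(f_N)(x)\big)\,d\Psi(x)^{-1}.$$
We compute its leading principal minors in the linear coordinates $(y_1-y_2,y_2,\dots,y_n)$. The first one is
$$l_1(f_N)\left(\frac{\cos\Theta_N}{l_1(f)}+\frac{\sin\Theta_N}{l_2(f)}+o(1)\right)>0.$$
The coordinate change and $d\Psi$ are unimodular and involve only the first two coordinates. So the minor of order $k\ge2$ is
$$(1+o(1))\prod_{i\le k}\frac{l_i(f_N)}{l_i(f)}>0.$$

Fix a large $N$. The cut-off lemma, conjugated by $f$, gives (12) for $f_N$, and also for every map sufficiently $C^1$-close to $f_N$ on $\Psi^{-1}(K')$. Adding $(K,\mathbb R^n)$ to the pairs $(K_\alpha,O_\alpha)$ gives injectivity on $\Psi^{-1}(K)$. It remains to approximate $f_N$ in $C^1$, together with its frame, by rational systems satisfying (11).

By the density lemma, we may replace $\Theta_N$ by a nearby angle of idle Cartesian data in the plane. We extend these data to $B_b$ by zero columns. We replace each $S_NV$, $V\in\mathcal W$, by the solution of (6) for the new angle with the same Goursat data, and we integrate (1) again. The transform changes arbitrarily little in $C^1$, and nothing changes on the lower part.

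By permutability, the result is the transform of Cartesian data. On the lower part these have the form (5), with the original polynomial data in the last block. Replace the block $A$ by a $C^1$-close polynomial one with the same value at $0$, and integrate (1) once more.

Near $B_r$, the data now agree with polynomial data of the form (5). By the corollary, those polynomial data have determinant $\det\Omega$ and transform $f$, also for complex arguments. So the lemma on polynomial data provides the required $\tilde f$, and the shear lemma is proved.

**Proposition.** *Let $\Psi$ be the time one map of a time dependent vector field with compact support in $\mathbb R^n\setminus B_r$. Then $\Psi$ is admissible.*

Among the vector fields that are bounded with all derivatives, let $\mathfrak g$ consist of those whose flow is admissible for all real times. The product formulas for the flows of a sum and of a bracket converge locally with all derivatives. Hence $\mathfrak g$ is a Lie algebra, closed under uniform limits with all derivatives.

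Let $\mathcal A$ be the space of smooth functions on $\mathbb R$ that vanish near $[-r,r]$ and have compactly supported derivative. Then
$$a(x_j)\,\partial_i\in\mathfrak g\qquad\text{for all }a\in\mathcal A\text{ and all }i,j.$$
For $i=j$, the flow is a reparametrization. For $i\ne j$, split $a$ into four monotone functions in $\mathcal A$, each supported on one side of $[-r,r]$, and use the shear lemma and signed permutations.

For $i\neq j$ and $a,\tilde a\in\mathcal A$, we have
$$[\tilde a(x_j)\partial_i,\ a(x_i)\partial_i]=a'(x_i)\,\tilde a(x_j)\,\partial_i.$$
If $i,j,k$ are distinct and $P$ is independent of $x_j$ and $x_k$, then
$$[\tilde a(x_k)\partial_j,\ P\,a(x_j)\partial_i]=P\,a'(x_j)\,\tilde a(x_k)\,\partial_i.$$
By induction, $\mathfrak g$ contains all fields $a_1(x_1)\cdots a_n(x_n)\partial_i$ with $a_k\in C_c^\infty(r,\infty)$. Passing to limits of sums, it contains all fields with compact support in $(r,\infty)^n$.

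A point outside $B_r$ has $|x_j|>r$ for some $j$. Shears depending on $x_j$ move its other coordinates above $r$, and one more shear does the same for $x_j$. So a neighbourhood of the point is carried into $(r,\infty)^n$ by a map that is admissible together with its inverse.

By conjugation and a partition of unity, $\mathfrak g$ contains all fields with compact support outside $B_r$. Approximating a time dependent field by fields that are piecewise constant in time proves the proposition.

## 5. Mapping theorem

Let $Q=(-1,1)^n$. We are now prepared to prove our main result.

**Theorem.** *Let $g:Q\to D$ be a smooth diffeomorphism onto a bounded domain $D\subset\mathbb R^n$, and let $\varepsilon:Q\to(0,\infty)$ be continuous. Then there is a real analytic orthogonal net $f$ that maps $Q$ diffeomorphically onto $D$ and satisfies $|f-g|<\varepsilon$.*

After a reflection, we may assume that $g$ preserves orientation. We may also assume
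$$\varepsilon(x)<\tfrac12\operatorname{dist}(g(x),\partial D). \tag{13}$$
By the disc theorem [11, Ch. 8], $g$ can be altered on a small ball about $0$ to a diffeomorphism $g_0:Q\to D$ that satisfies $|g_0-g|<\varepsilon/2$ and equals a translation $f_0$ near some $B_{r_0}$. Choose $r_0<r_1<\dots\to1$ and write $C_k=B_{r_k}$.

We construct rational systems $f_k$, regular on compact neighbourhoods $K_k$ of $C_k$, and diffeomorphisms $g_k:Q\to D$ such that
$$\overline D\subset\operatorname{int}f_k(K_k),\qquad g_k=f_k\ \text{ near }C_k. \tag{14}$$
For $k=0$, take a large cube as $K_0$. Along the way we choose compact sets $L_k\subset\Delta_{r_k}$ on which $\det\Omega_k\ne0$. We start with $L_0=\emptyset$, and $L_{k+1}$ will be a complex neighbourhood of $C_k$ containing $L_k$.

Suppose (14) holds. Let $C'$ be a cube strictly between $C_{k+1}$ and $C_{k+2}$. The embedding
$$j=(f_k|_{K_k})^{-1}\circ g_k:\ C'\to\mathbb R^n$$
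is the identity near $C_k$. Let $\rho_s$ be an isotopy of $\mathbb R^n$, starting at the identity and fixed near $C_k$, that shrinks $C'$ within itself into a cube on which $j=\mathrm{id}$. Then $\rho_s^{-1}\circ j\circ\rho_s$ joins $j$ to the inclusion through embeddings that are fixed near $C_k$.

By isotopy extension [11, Ch. 8], $j$ is the restriction of a diffeomorphism $\Psi$ as in the proposition, with $r=r_k$. Apply its admissibility to $f_k$, $K_k$, $L_k$ and the two pairs
$$(K_k,\ \mathbb R^n),\qquad \big(j(C'),\ g_k(\operatorname{int}C_{k+2})\big),$$
with a small number $\eta_k$. We obtain a rational system $f_{k+1}$, regular on $K_{k+1}=\Psi^{-1}(K_k)\supset C'$, and two diffeomorphisms $H_1,H_2$.

Since $f_{k+1}(K_{k+1})=H_1(f_k(K_k))$, the first condition in (14) persists for small $\eta_k$. The diffeomorphism $g_{k+1}=H_2\circ g_k:Q\to D$ equals $f_{k+1}$ on $C'$, which gives the second. It also equals $g_k$ outside $C_{k+2}$. By (11), a set $L_{k+1}$ can be chosen as required. This completes the induction.

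We take $\eta_k\le2^{-k-2}\min_{C_{k+2}}\varepsilon$. Then the $g_k$ converge to a map $f$ with $|f-g|<\varepsilon$. By (11), the $f_k$ converge uniformly on a complex neighbourhood of each $C_i$, and by (14) their limit on $C_i$ is $f$. So $f$ is real analytic and its partial derivatives are pairwise orthogonal.

Each $f_{i+1}$ embeds $C_i$, which is an open condition in $C^1$. By Cauchy's estimates, it passes to $f$ if all $\eta_k$ with $k>i$ are small enough. This imposes only finitely many conditions on each $\eta_k$. Thus $f$ is an injective local diffeomorphism.

Finally, (13) shows that $f$ maps $Q$ into $D$ and is proper as a map to $D$. Its image is therefore open and closed in $D$, and the theorem is proved.

Since inversions preserve orthogonal nets, the theorem holds equally for all domains of the conformal $n$-sphere that have an exterior point. In particular,

**Corollary (Riemann mapping theorem).** *A domain in $S^n$ that is not dense is the diffeomorphic image of $Q$ under a real analytic orthogonal net if and only if it is diffeomorphic to $\mathbb R^n$.*

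The proof does not cover dense domains, because (14) requires a neighbourhood of $\overline D$.

By (13), the difference $f-g$ tends to zero at $\partial Q$. Hence,

**Corollary (Dirichlet problem).** *Let $g:\overline Q\to\mathbb R^n$ be a smooth embedding. Then there are homeomorphisms $f:\overline Q\to g(\overline Q)$, arbitrarily uniformly close to $g$, that equal $g$ on $\partial Q$ and are real analytic orthogonal nets in $Q$.*

Thus, every curvilinear hexahedron carries a triply orthogonal system that is fitted to its six faces and induces the given parametrization on each of them. For $n\ge3$, continuity up to the boundary cannot in general be improved to $C^1$, since the boundary values would then have to be orthogonal nets themselves.

A smoothly embedded closed $k$-cube, $k<n$, can be thickened to an embedded $n$-cube. By Dupin's theorem, the coordinate submanifolds of an orthogonal net have diagonal second fundamental form. Restricting $f$, we obtain

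**Corollary.** *Every smooth embedding $[-1,1]^k\to\mathbb R^n$ is a uniform limit of topological embeddings with the same boundary values whose interiors are real analytic submanifolds with flat normal bundle, parametrized by curvature lines.*
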